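\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Asymptotically Optimal Embeddings\\ of Cyclic Groups in the Lee Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that, for fixed $e$ and $n\to\infty$, every cyclic group of order at most $(1-o(1))|S_{n,e}|$ is the image of the Lee sphere $S_{n,e}$ under a homomorphism of $\Z^n$. Thus, although Lee spheres of radius $e\ge2$ do not tile $\Z^n$ for $n\ge3$, they have lattice coverings whose density tends to $1$. It follows that the largest circulant graph of diameter $e$ and degree $\Delta$ has $(1+o(1))\Delta^e/e!$ vertices. This solves the degree-diameter problem for circulant graphs and abelian Cayley graphs asymptotically, for every fixed diameter. We also prove an asymptotic form of the conjecture of Horak and Gro\v{s}ek that cyclic groups minimize the embedding number, and we raise the lower bound in Rohrbach's problem on additive $2$-bases from $85/294$ to $\pi/8$.
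\end{abstract}

\noindent A perfect code is both a packing and a covering. Golomb and Welch \cite{GW} conjectured that in the Lee metric the two requirements are incompatible once the dimension is at least $3$ and the radius is at least $2$. Proofs of their conjecture, first for lattices and then in general, have recently been given by Chen, Huang and Luo \cite{CHL1,CHL2}. This leaves the question of how close to perfect a linear Lee code can be.\medskip

\noindent Horak and Gro\v{s}ek \cite{HG} made the question precise by means of homomorphisms from $\Z^n$ onto finite abelian groups. They introduced the embedding number of a group, bounded it from below by counting, and conjectured that no group does better than the cyclic group of the same order. The same counting bound limits the order of an abelian Cayley graph of given degree and diameter. For each radius $e\ge2$ the published constructions miss this bound by a constant factor, and the factor grows exponentially with $e$.\medskip

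\noindent We show that the counting bound is asymptotically attained, for every fixed radius and in every large cyclic group, including those of prime order. The main step is a general theorem that turns a probability density into a set of integers whose sums cover an interval with no asymptotic loss. It also applies to the postage stamp problem.

\section{Notation and Basic Notions}

\noindent The Lee sphere of radius $e$ is $S_{n,e}=\{x\in\Z^n:\sum|x_i|\le e\}$. For fixed $e$ we have $|S_{n,e}|=(1+o(1))(2n)^e/e!$. Let $G$ be an abelian group of order $k$ and let $\phi:\Z^n\to G$ be a surjective homomorphism. The spheres of radius $e$ centered at the words of $\ker\phi$ cover $\Z^n$ exactly when $\phi(S_{n,e})=G$, and the density of this covering is $|S_{n,e}|/k$. An equivalent condition is that the Cayley graph of $G$ with generators $\pm\phi(\mathbf e_i)$ has diameter at most $e$, where the $\mathbf e_i$ are the unit vectors. Cayley graphs of cyclic groups are called circulant.\medskip

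\noindent The \emph{embedding number} $\pi(n,G)$ of \cite{HG} is the minimum over $\phi$ of the sum, over $g\in G$, of the least Lee weight of a preimage of $g$. The minimum of $\pi(n,G)$ over abelian groups of order $k$ is $\pi(n,k)$. Thus
\begin{equation}\label{pi}
\pi(n,G)=\min_\phi\sum_{j\ge0}\bigl(k-|\phi(S_{n,j})|\bigr)\ \ge\ f(n,k):=\sum_{j\ge0}\max\{k-|S_{n,j}|,0\}.
\end{equation}

\noindent From now on $e\ge2$ is fixed, and all constants may depend on it. The symbol $[a,b]$ denotes an interval of integers or of reals, according to context, and $[N]=\{1,\dots,N\}$. The rank of an abelian group is its least number of generators. A \emph{pattern} is a word $\sigma\in\{0,\pm1\}^N$ whose support $I(\sigma)$ has exactly $e$ elements. For subsets $A_1,\dots,A_N$ of an abelian group we write
\[
\sigma\cdot A=\sum_{i\in I(\sigma)}\sigma_iA_i .
\]
A \emph{matching} is a set $F$ of patterns with pairwise disjoint supports. An $e$-set $J\subset[N]$ is \emph{mixed} for $F$ if it lies in the union of these supports but is not one of them. In that case, for $j\in J$, we denote by $\sigma^j$ the member of $F$ whose support contains $j$.

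\section{Coverings by Lee Spheres}

\noindent This section recalls the earlier work and states the main theorem.\medskip

\noindent Let $CC(\Delta,e)$ be the largest order of a circulant graph of degree at most $\Delta$ and diameter at most $e$. The connection with lattice coverings is developed in \cite{DoF}. Counting gives $CC(\Delta,e)\le(1+o(1))\Delta^e/e!$, and digit expansions give $CC(\Delta,e)\ge(1-o(1))(\Delta/e)^e$. For $e=2$ the two coefficients are $1/2$ and $1/4$. Vetr\'{\i}k \cite{Ve} reached $13/36$, and Pott and Zhou \cite{PZ} reached $25/64$ with more general abelian groups. Lewis \cite{Le} found tentative numerical support for the value $3/8$ in the cyclic case. For general $e$, Bevan, Erskine and Lewis \cite{BEL} obtained lower bounds $(c\Delta/e)^e$ with $c$ between $1.14$ and $1.21$. Without the requirement of symmetry, one asks for a small set $A$ whose $e$-fold sumset $eA$ is $\Z_k$. Whether $|A|=(\sqrt2+o(1))\sqrt k$ is possible for $e=2$ and infinitely many $k$ is a question in Green's list \cite{Gr}. For unrestricted graphs the Moore bound has recently been attained asymptotically \cite{CK}, but those graphs are too large to be abelian Cayley graphs.

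\begin{theorem}\label{main}
Let $e\ge2$ and $\eta>0$. If $n$ is sufficiently large, then for every $k\le(1-\eta)|S_{n,e}|$ there is a homomorphism $\phi:\Z^n\to\Z_k$ with $\phi(S_{n,e})=\Z_k$.
\end{theorem}

\noindent As in the constructions of Mrose \cite{Mr}, Kohonen \cite{Ko} and \cite{BEL}, our generating set is a union of structured pieces, and $e$ suitable pieces add up to a large tile. The difficulty is to place the pieces so that the tiles hardly overlap. We place them at random, so that almost every point lies in about $r$ tiles, with $r$ large. Then we thin every piece by the factor $r^{1/e}$ in such a way that $r$ overlapping tiles become complementary. This thinning is Theorem \ref{share}, and Sections 3--5 are devoted to it.\medskip

\noindent Several ingredients have predecessors. Vandermonde matrices over cyclotomic rings were used for secret sharing over arbitrary abelian groups in \cite{DF}. Section 4 builds a nearly complete hypergraph out of induced matchings, as was done for graphs, by other means, in \cite{AMS}. Section 5 was suggested by oblivious transfer and by additive randomized encodings \cite{HIKR}. A passage from densities to sets of integers was known when the number of representations tends to infinity \cite{CRV}; here only one representation can be afforded.

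\section{Gluing Sumsets}

\noindent In this section we show that sumsets designed separately for different $e$-sets of indices can be realized by a single family of sets. We always assume $N\ge e$.

\begin{lemma}\label{cyclo}
For every $N$ there are $d$, homomorphisms $\beta_1,\dots,\beta_N:\Z^d\to\Z^{ed}$ and a primitive vector $v\in\Z^{ed}$ with the following properties.

(a) For each $e$-set $I\subset[N]$, the map $\beta_I:(z_i)_{i\in I}\mapsto\sum\beta_i(z_i)$ is an isomorphism.

(b) Write $v=\sum_{i\in I}\beta_i(\nu_{I,i})$. For each $i$, the vectors $\nu_{I,i}$ with $I\ni i$ are distinct members of a basis of $\Z^d$.
\end{lemma}

\begin{proof}
Let $\zeta_1,\dots,\zeta_N$ be roots of unity of distinct odd prime orders $p_1,\dots,p_N$, and identify $\mathcal O=\Z[\zeta_1,\dots,\zeta_N]$ with $\Z^d$. Put $\beta_i(z)=z(1,\zeta_i,\dots,\zeta_i^{e-1})\in\mathcal O^e$ and $v=(0,\dots,0,1)$. For $i\ne j$ the order of $\zeta_j/\zeta_i$ is not a prime power, so $\zeta_i-\zeta_j$ is a unit. The Vandermonde determinant now gives (a).

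Lagrange interpolation gives $\nu_{I,i}=\prod_{j\in I\setminus\{i\}}(\zeta_i-\zeta_j)^{-1}$. The products $\prod_{j\ne i}(\zeta_i-\zeta_j)^{a_j}$ with $0\le a_j\le p_j-2$ form a basis of $\mathcal O$ over $\Z[\zeta_i]$. Multiplying by a unit, we see that so do the products with $-1\le a_j\le p_j-3$. These include all the $\nu_{I,i}$, which proves (b).
\end{proof}

\noindent The next lemma replaces an arbitrary finite abelian group by a cyclic one.

\begin{lemma}\label{cyclic}
For all $N$ and $K_0$ there is $\theta>0$ with the following property. Let $U$ be a finite abelian group of rank at most $K_0$, let $\eta>0$, and let $Q$ be a positive integer. Then there are a cyclic group $Z$ of order prime to $Q$, a set $T$ with $|T|^e|U|\le(1+\eta)|Z|$, maps $\psi_i:U\times T\to Z$ for $i\in[N]$, and maps $\rho_I:Z\to U$ for the $e$-sets $I\subset[N]$, such that:

(a) if $I(\sigma)=I$ and $\sum\sigma_ix_i=\rho_I(g)$, then $g=\sum\sigma_i\psi_i(x_i,t_i)$ for some $t_i\in T$;

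(b) every fiber of $\rho_I$ has at most $(1+\eta)|Z|/|U|$ elements;

(c) all the $\rho_I$ coincide on a set of at least $\theta|Z|$ elements.
\end{lemma}

\begin{proof}
Taking direct sums, we get maps $\beta_i$ satisfying Lemma \ref{cyclo}(a) with $K=ed\ge K_0$. Write $U=\Z^K/D\Z^K$ with $D=\mathrm{diag}(n_1,\dots,n_K)$, and fix a lift $\tilde x\in\Z^K$ of each $x\in U$. Let $L$ tend to infinity through multiples of $Q$. Put $L_j=n_jL+1$ and $\lambda_j=L_j\mathbf e_j-\mathbf e_{j+1}$, where $\mathbf e_{K+1}=0$. The quotient $Z=\Z^K/\langle\lambda_1,\dots,\lambda_K\rangle$ is cyclic of order $\prod L_j$. We represent its elements by the integer points of $\prod(-L_j/2,L_j/2]$. Put
\[
T=\{t\in\Z^d:\|t\|_\infty\le L/2+\sqrt L\},\qquad \psi_i(x,t)=\tilde x+D\beta_i(t).
\]
Then $|T|^e|U|=(1+o(1))|Z|$.

The parallelepiped $P_I=\beta_I([-\frac12,\frac12)^K)$ is a fundamental domain for $\Z^K$. Given $g$, take the vector $a\in\Z^K$ with $D^{-1}g/L-a\in P_I$; it is bounded independently of $L$. Put
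\[
g'=g-\sum a_j\lambda_j=g-LDa+O(1),
\]
and let $\rho_I(g)$ be the class of $g'$ in $U$. In the situation of (a) we have $g'-\sum\sigma_i\tilde x_i=D\beta_I(z)$ for an integer vector $z$ with $\|z\|_\infty\le L/2+O(1)$, and we take $t_i=\sigma_iz_i$.

The vector $a$ is constant on each of a bounded number of convex pieces of the box. In each piece the classes modulo $D\Z^K$ are equally frequent up to $O(L^{K-1})$, which gives (b). Finally, $a=0$ for all $I$ when $D^{-1}g/L$ lies in a small cube about the origin. This cube depends only on the $\beta_i$, which gives (c).
\end{proof}

\begin{lemma}\label{glue}
For all $N$, $w\ge1$ and $\eta>0$ there is a finite abelian group $C$ with the following property. Let $G$ be a finite abelian group and $\mathcal I$ a family of $e$-subsets of $[N]$. For $i\in I\in\mathcal I$ let $A_{I,i}\subset G$ be nonempty, with $\prod_{i\in I}|A_{I,i}|\le w$. For each pattern $\sigma$ with support $I\in\mathcal I$ put $A(\sigma)=\sum\sigma_iA_{I,i}$, and suppose that
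\begin{equation}\label{inv}
A(\sigma)+A_{I',i}=A(\sigma)\qquad\text{whenever } I'\in\mathcal I\setminus\{I\}\text{ and } i\in I\cap I'.
\end{equation}
Then there are nonempty sets $S_i\subset G\times C$ with $|S_i|^e\le(1+\eta)w|C|$ such that $\sigma\cdot S\supset A(\sigma)\times C$ for all these $\sigma$.

The group $C$ can be chosen of rank bounded in terms of $N$. Alternatively, it can be chosen cyclic, of order prime to a given integer.
\end{lemma}

\begin{proof}
We first equalize the sizes. Let $a$ be a large integer and $P=\lceil a^e/((1+\eta)w)\rceil$. For $I\in\mathcal I$, the numbers $n_i=\lfloor a/|A_{I,i}|\rfloor$, $i\in I$, have product at least $P$. Let $A'_{I,i}\subset G\times\Z_P$ be the product of $A_{I,i}$ with the progression $\bigl(\prod_{j\in I,\,j<i}n_j\bigr)\cdot[0,n_i-1]$. Any signed sum of these $e$ progressions is an interval of $\prod n_i$ integers. Hence $|A'_{I,i}|\le a$ and $\sum\sigma_iA'_{I,i}=A(\sigma)\times\Z_P$.

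Let $W=\Z_a^e$. If $i$ is the $s$-th element of $I$, choose a surjection $f_{I,i}:W\to A'_{I,i}$ that depends only on the $s$-th coordinate. Tensoring Lemma \ref{cyclo} with $W$ gives homomorphisms
\[
\bar\beta_i:W^d\to C_0=(\Z^{ed}/\Z v)\otimes W\cong W^{ed-1},\qquad \tau_{I,i}:W^d\to W,
\]
where $\tau_{I,i}(\nu_{I',i}\otimes t)$ equals $t$ if $I'=I$ and $0$ otherwise. Put $C=\Z_P\times C_0$ and
\[
S_i=\Bigl\{\Bigl(\sum_{I\in\mathcal I,\ I\ni i}f_{I,i}(\tau_{I,i}z),\ \bar\beta_i(z)\Bigr):z\in W^d\Bigr\}.
\]
Then $|S_i|^e\le|W|^{ed}=a^e|C_0|\le(1+\eta)w|C|$.

Let $\sigma$ have support $I\in\mathcal I$, and let $b\in C_0$. Choose $z_i$ with $\sum\sigma_i\bar\beta_i(z_i)=b$. For $t\in W$, replace each $z_i$ by $z_i+\sigma_i\nu_{I,i}\otimes t$. This changes neither $b$ nor any $\tau_{I',i}z_i$ with $I'\ne I$, and it adds $\sigma_it$ to $\tau_{I,i}z_i$. As $t$ varies, the terms belonging to $I$ therefore add up to every element of $A(\sigma)\times\Z_P$. The remaining terms contribute a fixed translation, which preserves this set by (\ref{inv}). So $\sigma\cdot S\supset A(\sigma)\times C$.

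This $C$ has bounded rank. For the cyclic version, start with a smaller $\eta$ and apply Lemma \ref{cyclic} to $U=C$. Then replace $C$ by $Z$, and $S_i$ by $\{(g,\psi_i(x,t)):(g,x)\in S_i,\ t\in T\}$.
\end{proof}

\section{Frames}

\noindent In this section we construct sets all of whose signed sums are nearly bijective onto one cyclic group. In addition, a typical $e$-tuple cannot be assembled from parts of several representations of the same element.\medskip

\noindent Let $U$ be a finite abelian group, with a \emph{shift} $c_\sigma\in U$ for each pattern $\sigma$ on $[N]$. An \emph{$\eta$-frame} consists of a set $\Omega$ with $|\Omega|^e\le(1+\eta)|U|$, maps $\varphi_i:\Omega\to U$ for $i\in[N]$, and maps $x_{\sigma,i}:U\to\Omega$ for $i\in I(\sigma)$, such that for each $\sigma$ the equation
\begin{equation}\label{decode}
u=c_\sigma+\sum\sigma_i\varphi_i(x_{\sigma,i}(u))
\end{equation}
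holds for all but at most $\eta|U|$ elements $u$. When it holds we say that $\sigma$ \emph{decodes} $u$. If $J$ is mixed for a matching $F$, the \emph{cross map} of $(F,J)$ is
\[
U\to\Omega^J,\qquad u\mapsto(x_{\sigma^j,j}(u))_{j\in J}.
\]
Our aim is to make the images of all cross maps small. When $J$ meets only two supports, this requires a quadratic construction.

\begin{lemma}\label{quad}
Let $R$ be a $2e$-set, and let $I_1,J$ be $e$-subsets with $J\notin\{I_1,R\setminus I_1\}$. Let $d=\binom{2e}{e}+2$, and let $q$ be a large prime. There are an orthogonal sum $W=\bigoplus_{i\in R}W_i$ of nondegenerate $d$-dimensional symmetric bilinear spaces over $\F_q$ and a subspace $\mathcal L\subset W$ of dimension $ed+1$ such that, with $W_I=\bigoplus_{i\in I}W_i$:

(a) for each $e$-set $I\subset R$, the space $\mathcal L\cap W_I$ is spanned by a vector $n_I\ne0$ all of whose components $n_{I,i}$ are isotropic;

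(b) $\ip ww=2\ip w{n_{I_1}}\ip w{n_J}$ for all $w\in\mathcal L$.
\end{lemma}

\begin{proof}
Color $J$ and $R\setminus J$ red, and all other $e$-sets blue. For each $i$ take independent vectors $n_{I,i}$, $I\ni i$. Let $\ip{n_{I,i}}{n_{I',i}}$ be $1/|I\cap I'|$ if $I$ and $I'$ have different colors, and $0$ otherwise. Adjoin a dual family of vectors spanning a totally isotropic space, and then an orthogonal hyperbolic plane. The result is a split nondegenerate space $W_i$ of dimension $d$.

Put $n_I=\sum_{i\in I}n_{I,i}$. Sets of different colors intersect, so $\ip{n_I}{n_{I'}}$ is $1$ for different colors and $0$ for equal colors. We consider subspaces $\mathcal L$ that contain all the $n_I$ and satisfy the following conditions, where $m=ed+1-\dim\mathcal L$ and $T_I=\mathcal L^\perp\cap W_I$.

(i) $\mathcal L$ is the sum of its radical $\mathcal R$ and the hyperbolic plane spanned by $n_{I_1}$ and $n_J$.

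(ii) Every $T_I$ has dimension $m$, and if $m>0$ it is not totally isotropic.

\noindent Projecting $\mathcal L$ to $W_I$ shows that $\dim T_I=ed-\dim\mathcal L+\dim(\mathcal L\cap W_{R\setminus I})$. So the dimension condition in (ii) is equivalent to (a). Also, (i) implies (b). The span of the $n_I$ satisfies (i). It satisfies (a) because the $n_{I,i}$ are independent, and its spaces $T_I$ contain adjoined hyperbolic planes. It remains to show that $\mathcal L$ can be enlarged as long as $m>0$.

By Witt's theorem, $\mathcal L^\perp/\mathcal R$ is a split space of dimension $2m$. Each $T_I$ embeds in it, since $n_I\notin\mathcal R$. We choose an isotropic $z\in\mathcal L^\perp$ that is orthogonal to no $T_I$ and, if $m\ge2$, to no totally isotropic hyperplane of any $T_I$. If $m=1$, any isotropic vector outside $\mathcal R$ will do, because the $T_I$ are anisotropic lines. If $m\ge2$, each $T_I$ has at most two totally isotropic hyperplanes, so $z$ has to avoid a bounded number of hyperplanes of $\mathcal L^\perp/\mathcal R$. This space has at least $q^{2m-1}$ isotropic vectors, and a hyperplane contains at most $2q^{2m-2}$ of them. So $z$ exists for large $q$. The space $\mathcal L+\F_qz$ satisfies (i) and (ii), with $T_I$ replaced by $T_I\cap z^\perp$.
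\end{proof}

\begin{lemma}\label{weak}
For every $N$ there is $\theta'>0$ with the following property. Let $J$ be mixed for $F$, let $\eta>0$, and let $Q$ be a positive integer. Then some cyclic group of order prime to $Q$ has an $\eta$-frame with zero shifts in which the cross map of $(F,J)$ takes at most $(1-\theta')|\Omega|^e$ values.
\end{lemma}

\begin{proof}
Let $q$ be a large prime.\medskip

\noindent\emph{Step 1.} We find $d$ bounded in terms of $e$, a set $R\subset[N]$ containing the supports of all the $\sigma^j$, and maps $\chi_i:\F_q^d\to\F_q^{ed}$, $i\in R$, with two properties.

(i) For each $\sigma$ with $I(\sigma)\subset R$ there is a set $D_\sigma\subset\F_q^{ed}$ of density at least $1-1/q$, each element of which has a chosen representation $u=\sum\sigma_i\chi_i(w_{\sigma,i}(u))$.

(ii) For $u\in\bigcap_{j\in J}D_{\sigma^j}$, the vector $(w_{\sigma^j,j}(u))_{j\in J}$ lies in a fixed hyperplane.\medskip

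Suppose first that $J$ meets at least three supports, among them $I_1,I_2,I_3$. Take $d=1$, $R=[N]$, and pairwise independent linear forms $l_1,l_2,l_3$ on $\F_q^e$ with sum zero. Choose $v_1,\dots,v_N\in\F_q^e$ one at a time, so that any $e$ of them are independent and $l_s(v_i)=0$ exactly when $i\in I_s\setminus J$. This is possible because $|I_s\setminus J|\le e-1$ and $q$ is large. Put $\chi_i(w)=wv_i$. Then (i) is clear, and (ii) follows from
\[
0=\sum_{s=1}^3l_s(u)=\sum_{s=1}^3\ \sum_{j\in J\cap I_s}\sigma^j_j\,l_s(v_j)\,w_{\sigma^j,j}(u).
\]

Suppose next that $J$ meets just two supports, $I_1=I(\sigma')$ and $I_2=I(\sigma'')$. Apply Lemma \ref{quad} to $R=I_1\cup I_2$. With $\xi=\sigma'-\sigma''$, put
\[
\chi_i(w)=\xi_i\,(w+\mathcal L,\ \ip ww)\in(W/\mathcal L)\times\F_q\cong\F_q^{ed}\qquad(w\in W_i).
\]
Let $\sigma$ have support $I\subset R$. Put $s_i=\sigma_i\xi_i$ and $y_i=s_iw_i$. Then $\sum\sigma_i\chi_i(w_i)=(y+\mathcal L,\sum s_i\ip{y_i}{y_i})$, where $y=\sum y_i$. The map $W_I\to W/\mathcal L$ is onto, and its fibers are the lines $y+\F_qn_I$. Since the $n_{I,i}$ are isotropic, the last coordinate is an affine function on such a line, with slope $2\sum s_i\ip{y_i}{n_{I,i}}$. The slope is a nonzero linear form in $y$. Let $D_\sigma$ be the image of the lines with nonzero slope. This gives (i).

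If $u\in D_{\sigma'}\cap D_{\sigma''}$, its two representations together form a vector $w=(w_i)_{i\in R}$ with $w\in\mathcal L$ and $\ip ww=0$. The slope condition for $\sigma'$ says that $\ip w{n_{I_1}}\ne0$. By Lemma \ref{quad}(b) we get $\ip w{n_J}=0$, which is (ii).\medskip

\noindent\emph{Step 2.} We bring in the indices outside $R$. Let $G$ be a product of copies of $\F_q^{ed}$: one indexed by $*$, and one, written $(\F_q^d)^I$, for each $e$-set $I\not\subset R$. The \emph{own} factor of an $e$-set $I$ is the factor $*$ if $I\subset R$, and the factor $I$ otherwise. Define $\tilde\chi_i:\F_q^d\to G$ as follows. The $*$-coordinate of $\tilde\chi_i(w)$ is $\chi_i(w)$ if $i\in R$, its $i$-th block in each factor $I\ni i$ is $w$, and all other entries are zero.

Let $G_i\le G$ be the product of the factors $I\not\ni i$, together with the factor $*$ if $i\notin R$. For every $e$-set $I$, the subgroup $G_I=\sum_{i\in I}G_i$ is the product of all factors except the own factor of $I$. Write $G_I$ as a direct sum of subgroups $A_{I,i}\le G_i$. Then (\ref{inv}) holds. For small $\delta>0$, Lemma \ref{glue} gives a group $U=G\times C$, of rank bounded in terms of $N$, and sets $S_i$ with
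\[
|S_i|^e\le(1+\delta)|U|/q^{ed},\qquad \sigma\cdot S\supset G_{I(\sigma)}\times C.
\]
To write $u\in U$ as $\sum\sigma_i(\tilde\chi_i(w_i)+b_i)$ with $b_i\in S_i$, it is now enough to match the own coordinate of $I(\sigma)$. If $I(\sigma)\not\subset R$ this is always possible. If $I(\sigma)\subset R$ we use the representation from (i), provided that the $*$-coordinate of $u$ lies in $D_\sigma$.\medskip

\noindent\emph{Step 3.} Apply Lemma \ref{cyclic} to $U$ with error $\delta$. Its constant $\theta$ depends only on $N$. Enumerate each $S_i$ as $b_i(1),\dots,b_i(s)$, with repetitions, where $s=\max|S_i|$. Put
\[
\Omega=\F_q^d\times[s]\times T,\qquad \varphi_i(w,a,t)=\psi_i(\tilde\chi_i(w)+b_i(a),\,t).
\]
Then $|\Omega|^e\le(1+\delta)^2|Z|$. We decode $g\in Z$ by representing $\rho_{I(\sigma)}(g)$ as in Step 2 and using Lemma \ref{cyclic}(a). By Lemma \ref{cyclic}(b) this fails for at most $2|Z|/q$ elements $g$, and there we define $x_{\sigma,i}$ arbitrarily. In particular $|\Omega|^e\ge(1-2/q)|Z|$.

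For at least $(\theta-2e/q)|Z|$ elements $g$, all the $\rho_I(g)$ agree and the procedure succeeds for all the $\sigma^j$. By (ii), the cross map sends these elements into a set of size $|\Omega|^e/q$. So it takes at most $|\Omega|^e/q+(1-\theta+2e/q)|Z|$ values. For large $q$ and small $\delta$ the lemma follows, with $\theta'=\theta/2$.
\end{proof}

\begin{theorem}\label{frame}
For all $N$ and $\eta>0$ there are a cyclic group $U$ and a set $\Omega$ such that, for every choice of shifts, there is an $\eta$-frame on $U$ and $\Omega$ in which every cross map takes at most $\eta|\Omega|^e$ values.
\end{theorem}

\begin{proof}
Choose $s$ with $(1-\theta')^s\le\eta$. For each of the finitely many pairs $(F,J)$ take $s$ frames from Lemma \ref{weak}. Choose all group orders pairwise coprime, and all errors so small that the product of the frames is an $\eta$-frame.

We introduce the shifts factor by factor. In a factor belonging to $(F,J)$, pick one index $i\in I(\sigma)$ for each $\sigma\in F$ and replace $\varphi_i$ by $\varphi_i-\sigma_ic_\sigma$. For each pattern $\tau$, the right side of (\ref{decode}) now differs from its original value by a constant $c'_\tau$, and $c'_\tau=0$ for $\tau\in F$. Replace $x_{\tau,i}(u)$ by $x_{\tau,i}(u-c'_\tau)$. This gives a frame with the required shifts and the same cross map for $(F,J)$. Finally, the image of a cross map in the product is the product of its images in the factors.
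\end{proof}

\section{Sharing a Cyclic Group}

\noindent In this section we make several signed sums cover complementary parts of a cyclic group. The sums $A+B$ and $A-B$ will have different partners, so we first show that they can be steered independently.

\begin{lemma}\label{two}
Let $r\ge2$ be a power of $2$, let $\eta>0$, and let $Q$ be a positive integer. There are a cyclic group $Y$ of order prime to $Q$, a subset $Y'$ with $|Y'|\ge(1-\eta)|Y|$, maps $\kappa_+,\kappa_-:Y\to\F_r$, and subsets $B$ and $A(a,b)$, $a,b\in\F_r$, of $Y$ such that $|A(a,b)||B|\le(1+\eta)|Y|/r$ and
\[
y\in A(\kappa_+(y),b)+B,\qquad y\in A(a,\kappa_-(y))-B\qquad(y\in Y',\ a,b\in\F_r).
\]
\end{lemma}

\begin{proof}
At first we allow $Y$ to be any finite abelian group. By taking products we may then assume $r=2$. Let $V$ be a large elementary abelian $2$-group, linearly ordered in any way, and let $\F$ be the field of order $|V|/2$. For each $s\in V\setminus\{0\}$, label the pairs $\{p,p+s\}$ bijectively by elements $[p]_s\in\F$. Put
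\[
G=V\times\prod_{s\ne0}\F^2\times\prod_{P\in\binom V2}\Z_4^2 .
\]
For $p\in V$, let $G_p$ be the subgroup defined by these conditions: the $V$-coordinate is zero; each $s$-coordinate lies on the line $\F\cdot(1,[p]_s)$; and the $P$-coordinate is zero whenever $p\in P$.

Let $p\ne p'$. Their lines agree only for $s=p+p'$. Hence $G_p+G_{p'}$ consists of all elements whose $V$-coordinate and $\{p,p'\}$-coordinate vanish and whose $(p+p')$-coordinate lies on the common line. Its index is $8|V|^2$. Apply Lemma \ref{glue}, with $2$ in place of $e$, to two copies of $V$ and the pairs $(p,p')$ with $p\ne p'$. For such a pair use $G_p$ and a transversal of $G_p\cap G_{p'}$ in $G_{p'}$. We obtain $Y=G\times C$ and sets $S_p,S'_{p'}$, each of size at most $((1+\eta)|Y|/(8|V|^2))^{1/2}$, with
\[
S_p\pm S'_{p'}\supset(G_p+G_{p'})\times C .
\]

For $p\in P$, let $t(p,P)$ be $0$ if $p$ is the smaller element of $P$, and $1$ otherwise. Let $a,b\in\{0,1\}$. For $\epsilon\in\{0,1\}^2$ define $g_{p,\epsilon}\in G$ to have $V$-coordinate $p$ and $P$-coordinate $\epsilon+(2a+t,2b+t)$, where $t=t(p,P)$, for each $P\ni p$. Define $g'_{p'}$ to have $V$-coordinate $p'$ and $P$-coordinate $(-t,t)$, where $t=1-t(p',P)$, for each $P\ni p'$. All other coordinates are zero. Put
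\[
A(a,b)=\bigcup_{p,\epsilon}(g_{p,\epsilon}+S_p),\qquad B=\bigcup_{p'}(g'_{p'}+S'_{p'}).
\]
Then $|A(a,b)||B|\le(1+\eta)|Y|/2$.

Let $Y'$ consist of those $y$ whose $V$-coordinate $s$ is nonzero and whose $s$-coordinate $(z,z')$ has $z\ne0$. Its density is at least $1-3/|V|$. Such a $y$ determines the pair $P=\{p,p'\}$ with $p+p'=s$ and $[p]_s=z'/z$. Define $\kappa_\pm(y)$ by writing its $P$-coordinate as $\epsilon+2(\kappa_+(y),\kappa_-(y))$, and define $\kappa_\pm$ arbitrarily outside $Y'$. The $P$-coordinates of $g_{p,\epsilon}+g'_{p'}$ and $g_{p,\epsilon}-g'_{p'}$ are
\[
\epsilon+2(a,\,b+t)\qquad\text{and}\qquad\epsilon+2(a+t,\,b),\qquad t=t(p,P).
\]
We can give $t$ either value by choosing which element of $P$ is called $p$. Both inclusions follow.

To make the group cyclic, write $Y=\prod\Z_{n_j}$ and take large distinct primes $q_j\nmid Q$. Define $\iota:Y\to\prod\Z_{q_j}$ by $\iota(y)_j=\lceil q_jy_j/n_j\rceil$. The points $\iota(y)$ are the lower corners of boxes of nearly equal size that partition the new group. Each coordinate of $\iota(x)\pm\iota(x')-\iota(x\pm x')$ is $0$ or $\pm1$. Replace $B$ by $\iota(B)$, and $A(a,b)$ by $\iota(A(a,b))+\prod[-1,\lceil q_j/n_j\rceil]$. A new sum or difference contains the whole box of $y$ whenever the old one contains $y$. Pull back $Y'$ and $\kappa_\pm$ along the boxes. All densities change by factors tending to $1$ as the $q_j$ grow, so it suffices to start with a smaller $\eta$.
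\end{proof}

\noindent By a \emph{register} with error $\eta$ we mean a product $Y_2\times\dots\times Y_e$ of groups from Lemma \ref{two}, together with the map $\kappa(y)=\sum_j\kappa_+(y_j)$.

\begin{lemma}\label{many}
Let $r\ge2^{e-1}$ be a power of $2$. Let $\Sigma\subset\{\pm1\}^e$ be nonempty and contain no two opposite vectors. For $\sigma\in\Sigma$ let $Y_\sigma$ be a register with error $\eta<1$, and let $\alpha_\sigma\in\F_r$ and $c_\sigma\in Y_\sigma$. Put $Y=\prod_\sigma Y_\sigma$. Then there are $A_1,\dots,A_e\subset Y$ with $\prod|A_j|\le(1+O(\eta))|Y|/r$ such that, for each $\tau\in\Sigma$, the set $\tau\cdot A$ contains all but $O(\eta)|Y|$ of the elements $y$ with $\kappa(y_\tau+c_\tau)=\alpha_\tau$.
\end{lemma}

\begin{proof}
By translating $A_1$ we may assume that all $c_\sigma=0$. Write $Y_\sigma=\prod_{j=2}^eY_{\sigma,j}$. Choose $\vartheta_2,\dots,\vartheta_e\in\F_r$ independent over $\F_2$. Consider the arrays $(a_{\sigma,j},b_{\sigma,j},t_\sigma)$ over $\F_r$ satisfying
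\begin{equation}\label{array}
\sum_ja_{\sigma,j}=\alpha_\sigma,\qquad b_{\sigma,j}=a_{\sigma,j}+\vartheta_jt_\sigma,\qquad\sum_\sigma t_\sigma=0 .
\end{equation}
There are $r^{(e-1)|\Sigma|-1}$ of them. Let $A_1$ be the union, over these arrays, of the sets $\prod_{\sigma,j}\sigma_1A(a_{\sigma,j},b_{\sigma,j})$. For $j\ge2$, let $A_j$ be the product of the sets $\sigma_jB\subset Y_{\sigma,j}$, $\sigma\in\Sigma$, with zero in all other factors. The bound on $\prod|A_j|$ follows.

Fix $\tau$. For a given array, the factor $Y_{\sigma,j}$ receives the set $\tau_1\sigma_1(A(a_{\sigma,j},b_{\sigma,j})\pm B)$. The minus sign occurs for $j$ in $D_\sigma=\{j:\tau_j\sigma_j\ne\tau_1\sigma_1\}$. Let $\kappa(y_\tau)=\alpha_\tau$, and suppose that every $y'_{\sigma,j}=\tau_1\sigma_1y_{\sigma,j}$ lies in $Y'_{\sigma,j}$. This excludes $O(\eta)|Y|$ elements. By Lemma \ref{two} it is enough to find an array with
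\[
a_{\sigma,j}=\kappa_+(y'_{\sigma,j})\quad(j\notin D_\sigma),\qquad b_{\sigma,j}=\kappa_-(y'_{\sigma,j})\quad(j\in D_\sigma).
\]
For $\sigma=\tau$ the set $D_\sigma$ is empty, and the first equation of (\ref{array}) holds by assumption. For $\sigma\ne\tau$ the set $D_\sigma$ is nonempty. The first equation is then a linear equation for $t_\sigma$ with coefficient $\sum_{j\in D_\sigma}\vartheta_j\ne0$, so it can be solved. The last equation determines $t_\tau$.
\end{proof}

\begin{theorem}\label{share}
Let $r\ge2^{e-1}$ be a power of $2$, and let $\eta>0$. Let $\mathcal F$ be a set of matchings on $[N]$ such that no pattern belongs to two of them and $\bigcup\mathcal F$ contains no two opposite patterns. Let $\alpha:\bigcup\mathcal F\to\F_r$ be any map. Then there are an integer $m$ and maps $\kappa_F:\Z_m\to\F_r$, $F\in\mathcal F$, with the following property. For all shifts $c_\sigma\in\Z_m$ there are sets $A_1,\dots,A_N\subset\Z_m$ with
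\[
|A_i|^e\le(1+\eta)\,m/r
\]
such that, whenever $\sigma\in F\in\mathcal F$, the set $c_\sigma+\sigma\cdot A$ contains all but at most $\eta m$ elements of $\kappa_F^{-1}(\alpha(\sigma))$.
\end{theorem}

\begin{proof}
Let $\delta$ be small; implied constants may depend on $|\mathcal F|$. Take $U$ and $\Omega$ from Theorem \ref{frame} with error $\delta$. A \emph{slot} is a pair $\omega=(F,u)\in\mathcal F\times U$. Give each slot a register $Y_\omega$ with error $\delta$, and put $G=\prod Y_\omega$. Let $C$ be the cyclic group of Lemma \ref{glue} for the index set $[N]\times\Omega$, error $\delta$, and $w=(1+O(\delta))|G|/r$, with the constant of Lemma \ref{many}. All cyclic factors can be chosen of pairwise coprime orders. So $U\times G\times C$ is a cyclic group $\Z_m$, and it does not depend on the shifts. Define
\[
\kappa_F(u,y,z)=\kappa(y_{(F,u)}).
\]

Given the shifts, take the frame of Theorem \ref{frame} for their $U$-components. If $\sigma\in F$ decodes $u$, we call
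\[
E(\sigma,u)=\{(i,x_{\sigma,i}(u)):i\in I(\sigma)\}\subset[N]\times\Omega
\]
an \emph{edge} of the slot $(F,u)$. The edges of a slot $\omega$ are pairwise disjoint; let $V_\omega$ be their union. An edge $E$ is \emph{clean} if it is an edge of every slot $\omega$ with $E\subset V_\omega$.

Suppose that $E=\{(j,x_j):j\in J\}$ lies in $V_{(F,u)}$ but is not an edge of that slot. Then $J$ is mixed for $F$, and $(x_j)$ is a value of the cross map of $(F,J)$. So for each $J$ at most $|\mathcal F|\delta|\Omega|^e$ edges are not clean. By (\ref{decode}), $\sigma$ and $E(\sigma,u)$ determine $u$. Hence each $\sigma\in\bigcup\mathcal F$ decodes $u$ with a clean edge for all but $O(\delta)|U|$ elements $u$.

Let $E$ be a clean edge. Each slot of which $E$ is an edge gives a pattern $\sigma$ with $E=E(\sigma,u)$. These patterns have the same support. They are distinct, because $\sigma$ and $E$ determine the slot, and no two are opposite. Apply Lemma \ref{many} to the registers of these slots, with the values $\alpha(\sigma)$ and the corresponding components of the shifts $c_\sigma$. This gives one set for each $v\in E$. For every other slot $\omega$ there is a vertex $v\in E\setminus V_\omega$, because $E$ is clean. Multiply the set of one such vertex by the whole of $Y_\omega$, and the sets of the other vertices by $\{0\}\subset Y_\omega$. We obtain sets $A_{E,v}\subset G$ with $\prod_v|A_{E,v}|\le w$.

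We check (\ref{inv}). A signed sum of the $A_{E,v}$ is invariant under every element of $G$ that vanishes in the slots of $E$. Let $\omega$ be such a slot, and let $E'\ne E$ be a clean edge with $v\in E\cap E'$. Then $E'$ is not an edge of $\omega$, since it meets $E$. As $v\in V_\omega$, the set $A_{E',v}$ vanishes in $\omega$, as required.

Lemma \ref{glue} now gives sets $S_v\subset G\times C$. Put
\[
A_i=\bigcup_{x\in\Omega}\{\varphi_i(x)\}\times S_{(i,x)} .
\]
Then $|A_i|^e\le|\Omega|^e(1+\delta)w|C|\le(1+O(\delta))m/r$. Suppose that $\sigma\in F$ decodes $u$ with a clean edge. Then $c_\sigma+\sigma\cdot A$ contains $\{(u,y)\}\times C$ for all but $O(\delta)|G|$ of the elements $y$ with $\kappa(y_{(F,u)})=\alpha(\sigma)$. The theorem follows on taking $\delta$ small.
\end{proof}

\section{From Densities to Sets of Integers}

\noindent Let $\mu$ be a probability density that is continuous on an interval $[\delta_0,1]\subset[0,1]$ and zero outside it. For $\sigma\in\{\pm1\}^e$ let $g_\sigma$ be the density of $\sum\sigma_iX_i$, where the $X_i$ are independent with density $\mu$. It is uniformly continuous, since $e\ge2$. We treat two cases together. In the \emph{signed case}, $\mathcal S=\{\pm1\}^e$, $\mathcal W=\{-e,\dots,e\}$ and $0<a<b<1/2$. In the \emph{positive case}, $\mathcal S=\{(1,\dots,1)\}$, $\mathcal W=\{0\}$ and $0<a<b\le1$.

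\begin{theorem}\label{transfer}
Suppose that
\[
\frac1{e!}\sum_{\sigma\in\mathcal S}\sum_{w\in\mathcal W}g_\sigma(t+w)\ge\gamma>0\qquad(a\le t\le b).
\]
Then, as $k\to\infty$, there is a set $A\subset\Z$ with $|A|^e\le(1+o(1))k/\gamma$ such that every integer $x\in[ak,bk]$ satisfies $x+wk=\sum_{i=1}^e\sigma_ia_i$ for some $w\in\mathcal W$, $\sigma\in\mathcal S$ and $a_i\in A$. If $\delta_0>0$, the elements of $A$ can be taken nonnegative.
\end{theorem}

\begin{proof}
Fix a small $\eta>0$. We choose large integers $N_0,\ell,r,N$ in this order, with $r$ a power of $2$, and then let $k\to\infty$.\medskip

\noindent\emph{Step 1: shapes.} Take $N_0$ with $e!\binom{N_0}e\ge(1-\eta)N_0^e$. Take $\beta_1,\dots,\beta_{N_0}$ from Lemma \ref{cyclo}, and put $K=ed$. For large $L$ put $M=L^K$, define $\psi:\Z^K\to\Z$ by $\psi(\mathbf e_j)=L^{j-1}$, and let
\[
B_s=\{\psi(\beta_s(z)):z\in\Z^d,\ \|z\|_\infty\le L/2+\sqrt L\}.
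\]
Then $B_s=-B_s$, $|B_s|^e\le(1+o(1))M$, and $B_s\subset[-C_0M,C_0M]$, where $C_0$ depends only on $N_0$. For each $e$-set $I\subset[N_0]$ and each integer $y$ there is an integer $t$ with
\begin{equation}\label{tile}
y-tM+[-e,e]\subset\sum_{s\in I}B_s .
\end{equation}
Indeed, $y\equiv\psi(g)\pmod M$ for some $g\in[0,L-1]^K$. The map $\psi$ sends each $L\mathbf e_j-\mathbf e_{j+1}$ to $0$ or $M$. As in Lemma \ref{cyclic}, subtracting a bounded combination of these vectors from $g$ gives $g'$ with $\|\beta_I^{-1}g'\|_\infty\le L/2+O(1)$. The same bound holds for $g'+i\mathbf e_1$ with $|i|\le e$, which proves (\ref{tile}). Fix $\ell\ge(eC_0+2)/\eta$.\medskip

\noindent\emph{Step 2: random placement.} Put $H=\lfloor(1-4\eta)\gamma N^e/r\rfloor$. Independently give each $i\in[N]$ a uniform shape $s_i\in[N_0]$ and a position $p_i=\lfloor HX_i\rfloor$, where $X_i$ has density $\mu$. We consider only patterns whose signs belong to $\mathcal S$. The \emph{height} of $\sigma$ is $\sum\sigma_ip_i$. If the shapes on its support are distinct, its \emph{kind} is the set $\{(s_i,\sigma_i):i\in I(\sigma)\}$. Let $Z(P,t)$ be the number of patterns of kind $P$ and height $t$. Let $g_P$ be the density $g_\sigma$ for the signs occurring in $P$. Riemann sums give, uniformly in $t$ as $N\to\infty$,
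\[
\mathbb E\,Z(P,t)=\frac{N^e}{N_0^eH}\,g_P(t/H)+o(1).
\]
Hence, for large $N$ and $aH\le j\le bH$,
\begin{equation}\label{mean}
\sum_P\sum_{w\in\mathcal W}\mathbb E\,Z(P,j+wH)\ge(1+2\eta)r .
\end{equation}

Two patterns that are neither equal nor opposite have two prescribed heights with probability $O(H^{-2})$. To see this, fix all positions except two at which the patterns are linearly independent. There are $O(N^{2e-1})$ pairs of patterns with intersecting supports, and $N^{2e-1}/H^2\to0$. Patterns with disjoint supports are independent, and opposite patterns have different kinds. Therefore $\mathrm{Var}\,Z(P,t)\le\mathbb E\,Z(P,t)+o(1)=O(r)$.

Cut the integers of $[aH,bH]$ into \emph{blocks} of $\ell$ consecutive integers, discarding fewer than $\ell$. A block $\mathcal B$ is \emph{good} if the patterns with heights in $\mathcal B+H\mathcal W$ form a matching and
\begin{equation}\label{good}
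\sum_P\sum_{w\in\mathcal W}\ \min_{j\in\mathcal B}Z(P,j+wH)\ge r .
\end{equation}
Two opposite patterns never both belong to blocks: in the signed case all blocks lie in $(0,H/2)$, and in the positive case there are no opposite patterns. So the first condition fails with probability $o(1)$. Each mean $\mathbb E\,Z(P,j+wH)$ varies by $o(1)$ over a block. The sum of $|Z-\mathbb EZ|$ over all $P$, $w$ and $j\in\mathcal B$ has expectation $O(\sqrt r)$, with a constant independent of $r$ and $N$. By (\ref{mean}) and Markov's inequality, (\ref{good}) fails with probability at most $\eta$ once $r$ is large. Fix a placement in which at most a fraction $2\eta$ of the blocks are not good.

For each good block, use (\ref{good}) to choose a pair $(P_\alpha,w_\alpha)$ for every $\alpha\in\F_r$, and distinct patterns $\sigma(\alpha,j)$, $j\in\mathcal B$, of kind $P_\alpha$ and height $j+w_\alpha H$. These $r\ell$ patterns form a matching $F_{\mathcal B}$. Label $\sigma(\alpha,j)$ by $\alpha$. Apply Theorem \ref{share} to these matchings with error $\eta/(r\ell)$. The resulting $m$ does not depend on $k$.\medskip

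\noindent\emph{Step 3: covering most integers.} Given $k$, take the least $L$ with $HmM\ge k$. Then $k/(mM)=H+o(1)$. Give $\sigma(\alpha,j)$ the shift $-w_\alpha k$ modulo $m$, and lift the sets of Theorem \ref{share} to sets $A_i\subset[0,m-1]$. Put
\[
A'=\bigcup_{i\in[N]}\bigl(A_i+m\cdot B_{s_i}+mMp_i\bigr),
\]
where $m\cdot B$ denotes a dilate. Then
\[
|A'|^e\le N^e(1+\eta)\frac mr(1+o(1))M\le(1+O(\eta))\frac k\gamma .
\]
If $\delta_0>0$, then all $p_i\ge C_0$, so $A'$ is nonnegative.

Let $\mathcal B$ be a good block and $F=F_{\mathcal B}$. At most $\eta m$ residues modulo $m$ are exceptional in Theorem \ref{share} for some member of $F$. Let $x$ have any other residue, and let $x/(mM)$ lie between the ends of $\mathcal B$, at distance at least $eC_0+1$ from both. Put $\alpha=\kappa_F(x)$, $w=w_\alpha$ and $y=\lfloor(x+wk)/m\rfloor$. Take $t$ from (\ref{tile}) for the shapes of $P_\alpha$. Since $|y-tM|\le eC_0M$, we have $|t-wH-x/(mM)|\le eC_0+1$. Thus $t=j+wH$ with $j\in\mathcal B$.

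The pattern $\sigma=\sigma(\alpha,j)$ has height $t$. By the choice of its shift, there are $a_i\in A_i$ with $\sum\sigma_ia_i\equiv x+wk\pmod m$. The integer $(x+wk-\sum\sigma_ia_i)/m$ differs from $y$ by at most $e$. By (\ref{tile}) it equals $tM+\sum\sigma_ib_i$ with $b_i\in B_{s_i}$. Hence
\[
x+wk=\sum\sigma_i(a_i+mb_i+mMp_i),
\]
which is a representation of the required form.\medskip

\noindent\emph{Step 4: the remaining integers.} Partition $\Z$ into the progressions $\rho+mMj+m\cdot[0,M-1]$ with $0\le\rho<m$. By Step 3 and the choice of $\ell$, only $O(\eta)Hm$ of them contain an integer of $[ak,bk]$ that is not yet represented. Let $T$ be the set of their first terms. Then $|T|M=O(\eta)k$, while $|T|$ is bounded as $k\to\infty$. We may assume $T\ne\emptyset$. With $s=\lceil(|T|M)^{1/e}\rceil$, the $e$ sets
\[
ms^{i}\cdot[0,s-1]\quad(0\le i\le e-2),\qquad T+ms^{e-1}\cdot[0,\lfloor M/s^{e-1}\rfloor]
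\]
are nonnegative, and their sum contains $T+m\cdot[0,M-1]$. Together they have at most $es+|T|=O((\eta k)^{1/e})$ elements. Add them to $A'$. Since $\eta$ was arbitrary, the theorem follows.
\end{proof}

\section{Embedding Cyclic Groups}

\noindent We now prove the main theorem and draw its consequences. We use the fact that, by digit expansion, any interval of $t$ integers lies in the $e$-fold sumset of a set of at most $e\lceil t^{1/e}\rceil$ integers. These can be taken nonnegative if the interval is.\medskip

\begin{proof}[Proof of Theorem \ref{main}]
Apply the signed case of Theorem \ref{transfer} with $\mu$ uniform on $[0,1]$. Every signed sum of the $X_i$ is uniform modulo $1$, so we may take $\gamma=2^e/e!$. Cover $[0,ak]$ and $[bk,k/2]$ by digit expansions, and let $a\to0$ and $b\to1/2$. The other half of $\Z_k$ is reached by changing all signs. We obtain elements $a_1,\dots,a_{n_1}\in\Z_k$ with
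\begin{equation}\label{n1}
n_1\le(1+o(1))\tfrac12(e!\,k)^{1/e}\qquad(k\to\infty),
\end{equation}
such that every residue is a signed sum of $e$ of them, repetitions allowed. If $k\le(1-\eta)|S_{n,e}|$ and $k$ exceeds a constant depending on $\eta$, then $n_1\le n$. We put $\phi(\mathbf e_i)=a_i$ for $i\le n_1$, and $\phi(\mathbf e_i)=0$ otherwise. For the remaining, bounded, values of $k$ we take $\phi(\mathbf e_i)=i$.
\end{proof}

\begin{corollary}
Let $e\ge2$ be fixed.

(a) The least density of a lattice covering of $\Z^n$ by $S_{n,e}$ tends to $1$ as $n\to\infty$.

(b) $CC(\Delta,e)=(1+o(1))\Delta^e/e!$ as $\Delta\to\infty$. The same formula holds for abelian Cayley graphs, and for the directed versions of both problems.

(c) The least size of a set $A\subset\Z_k$ with $eA=\Z_k$ is $(1+o(1))(e!\,k)^{1/e}$ as $k\to\infty$.
\end{corollary}

\begin{proof}
For (a), take $\ker\phi$ in Theorem \ref{main}. For (b) and (c), take the set $\{\pm a_i\}$ from (\ref{n1}). The opposite bounds hold because $\Delta$ elements of an abelian group have at most $\binom{\Delta+e}e$ sums of at most $e$ terms.
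\end{proof}

\noindent Horak and Gro\v{s}ek conjectured that $\pi(n,k)=\pi(n,\Z_k)$. Since $f(n,k)\ge k-1$, the next result confirms this up to a factor $1+o(1)$ when $k$ is polynomial in $n$. Its substance lies in the ranges where $k$ is comparable to some $|S_{n,e}|$.

\begin{corollary}
Fix $D$. As $n\to\infty$, uniformly for $k\le n^D$,
\[
f(n,k)\le\pi(n,k)\le\pi(n,\Z_k)\le f(n,k)+o(k).
\]
\end{corollary}

\begin{proof}
For $k<\sqrt n$ the map $\phi(\mathbf e_i)=i$ gives equality in (\ref{pi}). Otherwise choose $e\ge1$ with $n^{e-1/2}\le k<n^{e+1/2}$. Note that (\ref{n1}) holds trivially for $e=1$. In (\ref{pi}), the terms with $j<e$ in the two sums differ by $O(n^{e-1})=o(k)$. Use $(e+1)\lceil k^{1/(e+1)}\rceil=o(n)$ coordinates for a digit expansion, so that the terms with $j>e$ vanish. Let $n'=(1-o(1))n$ be the number of coordinates left.

If $n'\ge n_1$, we can arrange $\phi(S_{n,e})=\Z_k$. If $n'<n_1$, use a random selection of $n'$ of the elements $a_1,\dots,a_{n_1}$. A given residue keeps its representation with probability at least $((n'-e)/n_1)^e$. So for some selection
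\[
|\phi(S_{n,e})|\ge k\bigl((n'-e)/n_1\bigr)^e\ge(1-o(1))|S_{n,e}|.
\]
In both cases the terms with $j=e$ differ by $o(k)$.
\end{proof}

\begin{remark}
The moduli in our construction are very large, and the proof gives no useful rate of convergence. It does not decide the exact form of the Horak--Gro\v{s}ek conjecture. Our codes are not claimed to have minimum distance $2e+1$, so the proof says nothing about the existence of quasi-perfect codes.
\end{remark}

\section{Bases of Intervals}

\noindent We finish with the postage stamp problem of Rohrbach \cite{Ro}. Let $R_e(s)$ be the largest $k$ such that $[0,k]\subset eA$ for some set $A$ of $s$ nonnegative integers. Counting gives $R_e(s)\le(1+o(1))s^e/e!$. For $e=2$, Yu \cite{Yu} proved $\limsup R_2(s)/s^2\le0.4585$. Mrose's lower bound $2/7$ \cite{Mr} was improved by Kohonen \cite{Ko} to $85/294=0.2891\ldots$

\begin{theorem}
For every $e\ge2$,
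\[
\liminf_{s\to\infty}\frac{R_e(s)}{s^e}\ge\frac{\Gamma(1+1/e)^e}{e!}>\frac{0.56}{e!}.
\]
In particular, $\liminf R_2(s)/s^2\ge\pi/8=0.3926\ldots$
\end{theorem}

\begin{proof}
The function $\mu_0(x)=x^{1/e-1}/e$ is a probability density on $(0,1]$. By Dirichlet's integral, its $e$-fold convolution equals $\Gamma(1+1/e)^e$ throughout $(0,1]$. Restrict $\mu_0$ to $[\delta_0,1]$. As $\delta_0\to0$, the $e$-fold convolutions of the restrictions increase to this constant. By Dini's theorem the convergence is uniform on $[a,1]$, for every $a>0$. Normalizing a restriction to total mass $1$ only increases its convolution.

The positive case of Theorem \ref{transfer} therefore applies with $b=1$ and any $\gamma<\Gamma(1+1/e)^e/e!$. Cover $[0,ak]$ by a digit expansion and let $a\to0$. This gives the first inequality. For the second, $\log\Gamma$ is convex, so $\Gamma(1+1/e)^e\ge\exp\Gamma'(1)>0.56$.
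\end{proof}

\end{document}
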